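\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb, amsthm, amsmath, amsfonts, times}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{hypothesis}{Hypothesis P}

\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathcal H}
\newcommand{\G}{\mathcal G}
\newcommand{\PP}{\mathcal P}
\newcommand{\e}{\varepsilon}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\Var}{Var}

\title{Sharp bounds for partial sums of Dirichlet series in $\mathcal H^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bondarenko, Brevig, Saksman and Seip showed that the norm of the $N^{\text{th}}$ partial sum operator on the Hardy space $\HH^1$ of Dirichlet series lies between constant multiples of $\log\log N$ and $\log N/\log\log N$. We prove that the true order is $\log N/\log\log N$, with a constant asymptotically between $(1-\log 2)/\pi$ and $1/(2\pi)$. We also determine the order of the norm on $\HH^q$ uniformly for $1\leq q\leq 2$. Assuming a conjecture on cancellation in short sums of $p^{it}$ over primes, we obtain an asymptotic formula on $\HH^1$, with constant $1/(2\pi)$.
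\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the partial sum operator
\[
S_N\Big(\sum_{n\geq1}a_nn^{-s}\Big):=\sum_{n\leq N}a_nn^{-s}
\]
on the Hardy spaces of Dirichlet series introduced by Hedenmalm, Lindqvist and Seip \cite{HLS} and Bayart \cite{Bayart02}. For $1\leq q<\infty$, the space $\HH^q$ is the completion of the Dirichlet polynomials in the norm
\[
\|f\|_q:=\lim_{T\to\infty}\Big(\frac1{T}\int_{0}^{T}|f(it)|^q\,dt\Big)^{1/q}.
\]
We write $\|S_N\|_q$ for the norm of $S_N$ on $\HH^q$, and we set
\[
\ell(N):=\frac{\log N}{\log\log N}.
\]

For $1<q<\infty$ the norms $\|S_N\|_q$ are bounded, by work of Helson \cite{Helson}; see also \cite{AOS}. Konyagin, Queff\'elec, Saksman and Seip \cite{KQSS} found the best bound. On the space $\HH^\infty$ of bounded Dirichlet series the norm has order $\log N$ \cite{BCQ,BKQ}. The remaining case $q=1$ appears among the open problems of Saksman and Seip \cite{SS}. The best estimates that we know of are
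\begin{equation}\label{eq:BBSS}
\log\log N\ll\|S_N\|_1\ll\ell(N),
\end{equation}
due to Bondarenko, Brevig, Saksman and Seip \cite{BBSS}. The lower bound here is the one given by power series in $2^{-s}$. Upper bounds for general Dirichlet series have been studied by Bayart \cite{Bayart22}.

Our main result closes the gap in \eqref{eq:BBSS}.

\begin{theorem}\label{thm:main}
As $N\to\infty$,
\[
\Big(\frac{1-\log2}{\pi}+o(1)\Big)\frac{\log N}{\log\log N}\leq\|S_N\|_1\leq\Big(\frac1{2\pi}+o(1)\Big)\frac{\log N}{\log\log N}.
\]
\end{theorem}
\noindent
In particular, the estimate $\|S_Nf\|_1=o(\ell(N))$ for a fixed $f\in\HH^1$ cannot be improved. Indeed, by the uniform boundedness principle, for any positive $\delta_N\to0$ there is an $f\in\HH^1$ for which $\|S_Nf\|_1/(\delta_N\ell(N))$ is unbounded.

The same ideas describe the transition to the bounded range $q>1$.

\begin{theorem}\label{thm:uniform}
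Uniformly for $1\leq q\leq2$ and large $N$,
\[
\|S_N\|_q\asymp\min\Big(\frac1{q-1},\frac{\log N}{\log\log N}\Big).
\]
\end{theorem}

Both of these theorems are unconditional. The two constants in Theorem \ref{thm:main} differ by a factor of about $1.63$, and we have not been able to determine the correct one unconditionally. We can do so under the following assumption.

\begin{hypothesis}
For each fixed $\delta>0$ we have $\sum_{p\leq y}p^{it}=o(\pi(y))$ as $y\to\infty$, uniformly for $y\leq|t|\leq\exp(y^{1-\delta})$.
\end{hypothesis}
\noindent
This is what one predicts by treating the $p^{it}$ as independent random variables, and it is in the spirit of the conjectures of Granville and Soundararajan \cite{GS} on $\zeta(1+it)$. The Riemann hypothesis gives it in the shorter range $y\leq|t|\leq\exp(y^{1/2-\delta})$, which is not enough for our purpose.

\begin{theorem}\label{thm:asymptotic}
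Assume Hypothesis P. Then, as $N\to\infty$,
\[
\|S_N\|_1\sim\frac1{2\pi}\frac{\log N}{\log\log N}.
\]
\end{theorem}

We begin with the lower bound in Theorem \ref{thm:main}. If $Q$ is a product of $k$ distinct primes, then $\prod_{p\mid Q}\frac12(1+p^{-it})^2$ equals $Q^{-it}$ times a non-negative Riesz product $R$. Applying $S_Q$ essentially produces the conjugate function of $R$. By the classical converse of M. Riesz to Zygmund's $L\log L$ inequality, the $L^1$ norm of this conjugate is at least a constant times the mean value of $R\log R$, and that mean value is linear in $k$. This already gives the order of magnitude. To obtain the stated constant for every $N$, we smooth the cutoff and choose the primes at random.

We then turn to the upper bound. After localising to $n\asymp N$, we combine Pichorides' sharp form \cite{Pichorides} of Zygmund's inequality with the comparison of norms of Dirichlet polynomials due to Defant and P\'erez \cite{DP}.

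Theorem \ref{thm:asymptotic} requires a different example, namely a high power of $\sum_{p\leq y}p^{-s}$. Positivity is no longer available. In its place we show that almost all of the $L^1$ mass lies in narrow peaks which are very far apart, so that their contributions to the conjugate function cannot cancel. We isolate the peaks by an argument like the threshold decoding used in proofs of Shannon's coding theorem.

\section{Lower Bounds: Proof of Theorem \ref{thm:main}}

\subsection{Notation}
The letter $p$ always denotes a prime, $N$ is a large integer, and $\ell=\ell(N)$. Let $\T^\infty$ be the torus with coordinates $z=(z_p)_p$. Integrals with no variable indicated are taken with respect to its Haar probability measure. For a positive rational $r=\prod p^{v_p(r)}$ put $z(r):=\prod z_p^{v_p(r)}$. A trigonometric polynomial is a finite sum $f=\sum_r\widehat f(r)z(r)$. Following Bohr, we identify the Dirichlet polynomial $\sum a_nn^{-s}$ with $\sum a_nz(n)$, and then $\|\cdot\|_q$ is the norm of $L^q(\T^\infty)$; see \cite{Bayart02}. For real $x>0$, the operator $S_x$ retains the terms with $r\leq x$.

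The flow $\tau_tz:=(p^{it}z_p)_p$ preserves Haar measure. For $\phi\in L^1(\R)$ and $x>0$ define
\[
A_{\phi,x}f(z):=\int_\R\phi(t)x^{-it}f(\tau_tz)\,dt,\qquad\check\phi(u):=\int_\R\phi(t)e^{iut}\,dt.
\]
This operator multiplies $\widehat f(r)$ by $\check\phi(\log(r/x))$, and its norm on each $L^q$, $q\geq1$, is at most $\|\phi\|_{L^1(\R)}$. Let
\[
w(u):=\half\operatorname{meas}\{v\in[-1,1]:v\geq u\}=\half-\half\sgn(u)\big(1-(1-|u|)_+\big).
\]
For $T,L\geq1$ we use the Fej\'er and de la Vall\'ee Poussin kernels
\begin{align*}
F_T(t)&:=\frac{T(1-\cos(t/T))}{\pi t^2},&\check F_T(u)&=(1-T|u|)_+,&\|F_T\|_{L^1(\R)}&=1,\\
V_L(t)&:=\frac{\sin(Lt)\sin t}{\pi t^2},&\check V_L(u)&=w(|u|-L),&\|V_L\|_{L^1(\R)}&\ll\log(2L).
\end{align*}
Put $K_{x,T}:=A_{F_T,x}$, and let $W_{x,T}$ be the operator multiplying $\widehat f(r)$ by $w(T\log(r/x))$.

Finally, let $H$ be the conjugation operator, which multiplies $\widehat f(r)$ by $-i\sgn(\log r)$. It takes real functions to real functions. For a positive integer $n$ and a trigonometric polynomial $g$,
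\begin{equation}\label{eq:SH}
S_n\big(z(n)g\big)=\half z(n)\big(g+\widehat g(1)-iHg\big).
\end{equation}

\subsection{Conjugate functions}
The next two lemmata transfer classical inequalities from the circle. The first is proved by the argument of M. Riesz; see \cite[Chapter VII]{Zygmund}.

\begin{lemma}\label{lem:riesz}
Let $\PP$ be a set of $k$ primes, and let $R_\PP(z):=\prod_{p\in\PP}(1+\Re z_p)$. Then $\|R_\PP\|_1=1$ and
\[
\|HR_\PP\|_1\geq\frac2\pi(1-\log2)k.
\]
\end{lemma}
\begin{proof}
The function $R=R_\PP$ is non-negative and has mean $1$. For $\delta>0$ put
\[
\Phi:=\delta+R+iHR=1+\delta+2\sum_{r>1}\widehat R(r)z(r).
\]
Since a product of rationals exceeding $1$ exceeds $1$, we have $\int P(\Phi)=P(1+\delta)$ for every polynomial $P$. The values of $\Phi$ lie in a closed disc contained in the open right half-plane, and on this disc $\zeta\log\zeta$ is a uniform limit of polynomials. Hence $\int\Phi\log\Phi=(1+\delta)\log(1+\delta)$. Taking real parts and using $|\arg\Phi|\leq\pi/2$, we find
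\[
\int(R+\delta)\log(R+\delta)\leq\int(R+\delta)\log|\Phi|\leq\frac\pi2\|HR\|_1+(1+\delta)\log(1+\delta).
\]
Now let $\delta\to0$. The Fourier series of $\log(1+\cos\theta)$ begins $-\log2+2\cos\theta$, so by independence
\[
\int R\log R=\frac k{2\pi}\int_0^{2\pi}(1+\cos\theta)\log(1+\cos\theta)\,d\theta=(1-\log2)k.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:zygmund}
For each $A>2/\pi$ there is a constant $B(A)$ such that, for every non-zero trigonometric polynomial $g$ and $1<q\leq2$,
\begin{equation}\label{eq:zygmund}
\|Hg\|_1\leq\Big(\frac{Aq}{q-1}\log\frac{\|g\|_q}{\|g\|_1}+B(A)\Big)\|g\|_1.
\end{equation}
Moreover $\|Hg\|_q\ll(q-1)^{-1}\|g\|_q$, with an absolute implied constant.
\end{lemma}
\begin{proof}
Put $m_p=\lfloor D\log p\rfloor$, with $D$ so large that $\sum_pv_p(r)m_p$ has the same sign as $\log r$ whenever $\widehat g(r)\neq0$. For fixed $z$, the ordinary conjugate of the function $\theta\mapsto g((e^{im_p\theta}z_p)_p)$ is then $\theta\mapsto Hg((e^{im_p\theta}z_p)_p)$. The last assertion follows by applying the theorem of M. Riesz on the circle and integrating over $z$.

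Pichorides \cite{Pichorides} proved that for each $A>2/\pi$ there is a $B_0(A)$ such that
\[
\int_\T|\widetilde u|\leq A\int_\T|u|\log^+|u|+B_0(A)
\]
for all real $u$, where $\widetilde u$ is the conjugate function and the measure on $\T$ is normalised. Suppose that $\|g\|_1=1$. Apply this inequality on each of the above circles to $\Re(e^{i\alpha}g)$, and average over $z$ and $\alpha$. Since the mean of $|\Re(e^{i\alpha}\zeta)|$ is $\frac2\pi|\zeta|$, we obtain
\[
\|Hg\|_1\leq A\int|g|\log^+|g|+\frac\pi2B_0(A).
\]
Finally, Jensen's inequality for the probability measure with density $|g|$ gives
\[
\int|g|\log^+|g|\leq1+\int|g|\log|g|\leq1+\frac1{q-1}\log\int|g|^q.\qedhere
\]
\end{proof}

\subsection{Reduction to a smooth cutoff}
If $b$ is a positive integer then $S_N(z(b)f)=z(b)S_{N/b}f$, and so
\begin{equation}\label{eq:dilate}
\|S_{N/b}\|_q\leq\|S_N\|_q.
\end{equation}
Averaging over $b$ lets us centre a smooth cutoff wherever we like.

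\begin{lemma}\label{lem:smooth}
Fix $\e>0$, and let $N$ be large in terms of $\e$. If $0<x\leq N^{1-\e}$ and $T\geq1$, then every Dirichlet polynomial $f$ satisfies
\[
\|W_{x,T}f\|_1\leq\|S_N\|_1\|f\|_1+O\big(TN^{-\e}\|f\|_2\big).
\]
\end{lemma}
\begin{proof}
For $|v|\leq1$ put $x_v=xe^{v/T}$ and $b_v=\lfloor N/x_v\rfloor$. Then
\[
W_{x,T}=\half\int_{-1}^1S_{x_v}\,dv,\qquad\text{and we set}\qquad W':=\half\int_{-1}^1S_{N/b_v}\,dv.
\]
By \eqref{eq:dilate}, $\|W'f\|_1\leq\|S_N\|_1\|f\|_1$. Also $x_v\leq N/b_v\leq x_v(1+O(N^{-\e}))$. Hence for each $n$, the set of $v$ with $x_v<n\leq N/b_v$ has measure $O(TN^{-\e})$. The multipliers of $W_{x,T}$ and $W'$ therefore differ by $O(TN^{-\e})$, and the claim follows from the Cauchy--Schwarz inequality and Parseval's identity.
\end{proof}

\subsection{Choosing the primes}
Fix $0<\e<1/10$. Here and in Section \ref{sec:asymptotic} we write
\begin{equation}\label{eq:parameters}
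y:=(\log N)^{1+\e},\qquad M:=\pi(y),\qquad\rho(t):=\frac1M\sum_{p\leq y}p^{it}.
\end{equation}
Note that $y^\ell=N^{1+\e}$ and $\ell=o(M)$.

\begin{lemma}\label{lem:primes}
Let $k=\lfloor(1-2\e)\ell\rfloor$ and $T=N^{\e/2}$. For large $N$ there is a set $\PP$ of $k$ primes not exceeding $y$ such that $\|K_{1,T}R_\PP\|_2^2\leq2e^{\e\ell/2}$.
\end{lemma}
\begin{proof}
For any $\PP$, Parseval's identity gives
\[
\|K_{1,T}R_\PP\|_2^2\leq\sum_r|\widehat{R_\PP}(r)|^2\check F_T(\log r)=\int_\R F_T(t)\prod_{p\in\PP}\big(1+\half\cos(t\log p)\big)\,dt.
\]
By Maclaurin's inequality, the average of the right-hand side over all $k$-element sets of primes up to $y$ is at most
\begin{equation}\label{eq:average}
\int_\R F_T(t)\big(1+\half\Re\rho(t)\big)^k\,dt.
\end{equation}

Let $j=\lfloor\e\ell/3\rfloor$, so that $y^j\leq T$. We may write $\rho(t)^j=\sum_{n\leq T}c_nn^{it}$, where $0\leq c_n\leq j!/M^j$ and $\sum c_n=1$. Distinct integers $n,n'\leq T$ have $|\log(n/n')|\geq1/T$, and so
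\[
\int_\R F_T(t)|\rho(t)|^{2j}\,dt=\sum_nc_n^2\leq(j/M)^j.
\]
Thus the set where $|\rho(t)|>\e$ has measure at most $(j/(\e^2M))^j$ with respect to $F_T(t)\,dt$. Since $j=o(M)$, this is at most $e^{-\ell}$ for large $N$. Therefore \eqref{eq:average} is at most $(1+\e/2)^k+(3/2)^ke^{-\ell}\leq2e^{\e\ell/2}$.
\end{proof}

Take $k$, $T$ and $\PP$ as in Lemma \ref{lem:primes}. Put $R=R_\PP$ and $Q=\prod_{p\in\PP}p$, so that $Q\leq y^k\leq N^{1-\e}$. The function
\begin{equation}\label{eq:example}
f:=z(Q)R=\prod_{p\in\PP}\half(1+z_p)^2
\end{equation}
is a Dirichlet polynomial with $\|f\|_1=1$ and $\|f\|_2=(3/2)^{k/2}=N^{o(1)}$. From the definition of $w$,
\[
W_{Q,T}f=\half z(Q)\big(R-iHR+iHK_{1,T}R\big).
\]
Now $K_{1,T}R$ is non-negative with mean $1$, so \eqref{eq:zygmund} with $A=1$ and $q=2$ gives $\|HK_{1,T}R\|_1\leq\e\ell/2+O(1)$. By Lemmata \ref{lem:smooth} and \ref{lem:riesz},
\[
\|S_N\|_1\geq\|W_{Q,T}f\|_1-o(1)\geq\frac{1-\log2}\pi(1-2\e)\ell-\frac{\e\ell}4-O(1).
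\]
As $\e$ is arbitrary, this proves the lower bound in Theorem \ref{thm:main}. \qed

\section{Upper Bounds: Proof of Theorem \ref{thm:main}}

\subsection{Initial reduction}
Let $f$ be a Dirichlet polynomial and put $g=K_{N,1}f$. Then $g$ has length at most $eN$, and $\|g\|_q\leq\|f\|_q$ for all $q\geq1$. Comparing multipliers shows that
\[
S_Nf=W_{N,1}f+S_Ng-\half g.
\]
On Dirichlet polynomials $W_{N,1}$ coincides with $A_{V_L,1}$ for $L=\log N$. Hence, uniformly for $q\geq1$,
\begin{equation}\label{eq:localise}
\|S_Nf\|_q\leq\|S_Ng\|_q+O\big(\|f\|_q\log\log N\big).
\end{equation}

\subsection{Comparing norms}
The following bound is due to Defant and P\'erez \cite{DP}. We include the short proof.

\begin{lemma}\label{lem:DP}
Fix $q>1$. Uniformly for Dirichlet polynomials $g$ of length at most $X$, as $X\to\infty$,
\[
\|g\|_q\leq\exp\big((\half\log q+o(1))\ell(X)\big)\|g\|_1.
\]
\end{lemma}
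\begin{proof}
Let $Y=\log X/(\log\log X)^2$. Write $g=\sum_{a,j}g_{a,j}$, where $g_{a,j}$ collects the terms $n=ab$ in which $a$ has no prime factor exceeding $Y$, and $b$ is a product of exactly $j$ primes exceeding $Y$, counted with multiplicity. Here $j\leq\log X/\log Y=(1+o(1))\ell(X)$, and the number of pairs $(a,j)$ is at most $(2\log X)^{\pi(Y)+1}=e^{o(\ell(X))}$.

Each $g_{a,j}$ is obtained by integrating rotations of $g$ against a character, so $\|g_{a,j}\|_1\leq\|g\|_1$. It is also a monomial times a homogeneous polynomial of degree $j$. Any such homogeneous polynomial $P$ satisfies $\|P\|_q\leq q^{j/2}\|P\|_1$, by the hypercontractive inequality of Weissler \cite{Weissler} in the form given by Bayart \cite{Bayart02}. Summing over $a$ and $j$ proves the lemma.
\end{proof}

Fix $A>2/\pi$ and $1<q\leq2$. Apply \eqref{eq:SH} and \eqref{eq:zygmund} to $\overline{z(N)}g$, and use Lemma \ref{lem:DP} with $X=eN$. This gives
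\[
\|S_Ng\|_1\leq\Big(\frac{Aq\log q}{4(q-1)}+o(1)\Big)\ell\,\|g\|_1.
\]
By \eqref{eq:localise} with exponent $1$, we conclude that
\[
\limsup_{N\to\infty}\frac{\|S_N\|_1}{\ell(N)}\leq\frac{Aq\log q}{4(q-1)}.
\]
Letting $q\to1$ and $A\to2/\pi$ completes the proof of Theorem \ref{thm:main}. \qed

\section{Uniform Bounds: Proof of Theorem \ref{thm:uniform}}

For the lower bound, let $k=\lfloor\frac14\min((q-1)^{-1},\ell)\rfloor$, let $\PP$ consist of the first $k$ primes, and define $Q$ and $f$ as in \eqref{eq:example}. For large $N$ we have $Q\leq N^{1/3}$, so $b=\lfloor N/Q\rfloor$ satisfies $Q\leq N/b<Q+1$. Thus $\|S_N\|_q\geq\|S_Q\|_q$ by \eqref{eq:dilate}. We have $\|f\|_q^q\leq2^{k(q-1)}\|f\|_1\leq2$, while \eqref{eq:SH} and Lemma \ref{lem:riesz} give
\[
\|S_Qf\|_q\geq\|S_Qf\|_1\geq\frac{1-\log2}\pi k-1.
\]
Together with the trivial bound $\|S_N\|_q\geq1$, this shows that $\|S_N\|_q\gg k+1$.

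For the upper bound, \eqref{eq:SH} and Lemma \ref{lem:zygmund} give $\|S_N\|_q\ll(q-1)^{-1}$. It remains to treat $1\leq q\leq q_0:=1+1/\ell$. Let $f$ be any Dirichlet polynomial and let $g=K_{N,1}f$. By Lemma \ref{lem:DP} we have $\|g\|_2\leq e^{\ell}\|g\|_1$ for large $N$. H\"older's inequality, with $\vartheta=2(1-1/q_0)\leq2/\ell$, then yields
\[
\|S_Ng\|_q\leq\|S_Ng\|_{q_0}\ll\ell\|g\|_{q_0}\leq\ell\|g\|_1^{1-\vartheta}\|g\|_2^{\vartheta}\ll\ell\|g\|_1\leq\ell\|f\|_q.
\]
The theorem now follows from \eqref{eq:localise}. \qed

\section{The Sharp Constant: Proof of Theorem \ref{thm:asymptotic}}\label{sec:asymptotic}

By Theorem \ref{thm:main}, only the lower bound is needed. Fix $0<\e<1/10$, keep the notation \eqref{eq:parameters}, and set
\[
h:=\lfloor\half(1-3\e)\ell\rfloor,\qquad U:=e^{(1-2\e)h},\qquad\eta:=e^{-\e^2h/2}.
\]
Observe that $y=e^{o(h)}$, so $1/U$ and $\eta$ are eventually smaller than any fixed power of $1/y$. Also $\log U\leq y^{1/(1+\e)}$, so Hypothesis P gives
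\begin{equation}\label{eq:rho}
\rho(t)=o(1)\qquad\text{uniformly for }y\leq|t|\leq U.
\end{equation}
We work with the Dirichlet polynomials
\[
G(z):=\frac1{\sqrt M}\sum_{p\leq y}z_p,\qquad f_0:=\frac{G^{2h}}{\|G^{2h}\|_1}.
\]
The length of $f_0$ is at most $y^{2h}\leq N^{1-2\e}$, and $\|f_0\|_2=N^{o(1)}$ by Lemma \ref{lem:DP}.

\subsection{Isolating the peaks}
Put $\lambda=(1-\e)\sqrt h$, and define the good set
\[
\G:=\big\{z:|G(z)|>\lambda,\text{ and }|G(\tau_tz)|<\lambda\text{ for all }y\leq|t|\leq U\big\}.
\]
This is an open subset of $\T^\infty$.

\begin{lemma}\label{lem:good}
For large $N$ we have $\int_{\T^\infty\setminus\G}|f_0|\leq\eta$.
\end{lemma}
\begin{proof}
Keeping only the squarefree terms of $G^h$, and using $h=o(M)$, we get
\[
\|G^{2h}\|_1=\|G^h\|_2^2\geq M^{-h}\binom Mh(h!)^2=h^he^{-h+o(h)}.
\]
The inequality $\log u\leq u-1$ gives $|G|^{2h}\leq h^h\exp(2\sqrt h|G|-2h)$. Therefore
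\begin{equation}\label{eq:pointwise}
|f_0|\leq\exp\big(2\sqrt h|G|-h+o(h)\big).
\end{equation}
Since $|G|\leq\sqrt M$, we have $|G|\leq1+\max_{\omega^M=1}\Re(\omega G)$. Also
$\int\exp(\Re\sum_pc_pz_p)\leq\exp(\frac14\sum_p|c_p|^2)$ for any complex numbers $c_p$. Summing over pairs of $M^{\text{th}}$ roots of unity, we deduce that for $0\leq a,b\leq2\sqrt h$ and all real $t$,
\begin{equation}\label{eq:laplace}
\int\exp\big(a|G|+b|G\circ\tau_t|\big)\leq\exp\Big(\frac{a^2+b^2}4+2h|\rho(t)|+o(h)\Big).
\end{equation}

If $|G|\leq\lambda$ then $2\sqrt h|G|\leq2\lambda|G|+2\e\lambda\sqrt h$. So \eqref{eq:pointwise}, and \eqref{eq:laplace} with $a=2\lambda$, $b=0$ and $t=y$, give
\[
\int_{|G|\leq\lambda}|f_0|\leq\exp\big(\lambda^2+2\e\lambda\sqrt h-h+o(h)\big)=e^{-\e^2h+o(h)}.
\]
Next let $y\leq|t|\leq U$. The indicator function of $|G\circ\tau_t|\geq\lambda-1$ is at most $\exp(2\lambda(|G\circ\tau_t|-\lambda+1))$. Taking $a=2\sqrt h$ and $b=2\lambda$ in \eqref{eq:laplace}, and using \eqref{eq:rho}, we get
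\[
\int_{|G\circ\tau_t|\geq\lambda-1}|f_0|\leq e^{-\lambda^2+o(h)}.
\]
The derivative of $t\mapsto G(\tau_tz)$ is at most $\sqrt M\log y\leq y$ in modulus. Hence, if $|G(\tau_tz)|\geq\lambda$ somewhere in $y\leq|t|\leq U$, then $|G(\tau_tz)|\geq\lambda-1$ at one of $O(yU)$ fixed points in this range. Such $z$ therefore contribute at most $Ue^{-\lambda^2+o(h)}=e^{-\e^2h+o(h)}$, and the lemma follows.
\end{proof}

\subsection{Averages along the flow}
Let $f_1:=f_0\mathbf 1_\G$. For any $z$, two points of the open set $\{t\in\R:\tau_tz\in\G\}$ are either less than $y$ or more than $U$ apart. As $U\geq2y$, this set splits into open \emph{clusters} of diameter at most $y$, and points of different clusters are more than $U$ apart. For $z\in\G$, let $\beta(z)\in(0,y]$ be the measure of the cluster containing $0$. For $x>0$ define
\[
c_x(z):=\int_{-y}^yx^{-it}f_1(\tau_tz)\,dt,\qquad\psi_x:=\mathbf 1_\G\frac{|c_x|}{\beta},\qquad\kappa(x):=\int\psi_x.
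\]
The function $\psi_x$ is bounded by $\|f_0\|_\infty$. For any $z$, the function $t\mapsto\psi_x(\tau_tz)$ is constant on each cluster $C$, and
\begin{equation}\label{eq:cluster}
\int_C\psi_x(\tau_tz)\,dt=\Big|\int_Cx^{-it}f_1(\tau_tz)\,dt\Big|.
\end{equation}

\begin{lemma}\label{lem:averages}
Let $x>0$, and let $\phi\in L^1(\R)$ have finite total variation $\Var\phi$. Then
\[
\|A_{\phi,x}f_0\|_1=\kappa(x)\|\phi\|_{L^1(\R)}+O\Big(y\Var\phi+\eta\|\phi\|_{L^1(\R)}+\int_{|t|>U/2}|\phi(t)|\,dt\Big).
\]
\end{lemma}
\begin{proof}
Suppose first that $\phi$ is supported in $[-U/2,U/2]$, and let $\nu(t)$ be its variation on $[t-y,t+y]$. For given $z$, the support of $\phi$ meets at most one cluster $C$. If $t_0,t\in C$, then $|\phi(t)-\phi(t_0)|\leq\inf_C\nu$. Replacing $\phi$ by $\phi(t_0)$ on $C$ and using \eqref{eq:cluster}, we find
\[
\bigg||A_{\phi,x}f_1(z)|-\int_\R|\phi(t)|\psi_x(\tau_tz)\,dt\bigg|\leq2\int_\R\nu(t)|f_1(\tau_tz)|\,dt.
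\]
If no cluster meets the support, the left-hand side is zero. Since $\int_\R\nu\leq2y\Var\phi$, integrating over $z$ gives
\[
\|A_{\phi,x}f_1\|_1=\kappa(x)\|\phi\|_{L^1(\R)}+O(y\Var\phi).
\]
The choice $\phi=y^{-1}\mathbf 1_{[0,y]}$ shows in particular that $\kappa(x)\ll1$. By Lemma \ref{lem:good}, replacing $f_1$ by $f_0$ costs at most $\eta\|\phi\|_{L^1(\R)}$. For general $\phi$ we truncate to $[-U/2,U/2]$, which increases the variation by at most a bounded factor and produces the last error term.
\end{proof}

\begin{lemma}\label{lem:kappa}
For large $N$ there is an $x\in(0,N^{1-\e}]$ with $\kappa(x)\geq y^{-2}$.
\end{lemma}
\begin{proof}
Let $L=2h\log y+1$, so that $f_0=A_{V_L,1}f_0$. Restrict the integral defining $A_{V_L,1}f_0$ to $|t|\leq y$ and replace $f_0$ by $f_1$. This changes it by $O(1/y+\eta\log L)=o(1)$ in $L^1(\T^\infty)$. By Fourier inversion, the resulting function is
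\[
\int_{-y}^yV_L(t)f_1(\tau_tz)\,dt=\frac1{2\pi}\int_{-L-1}^{L+1}\check V_L(\xi)c_{e^\xi}(z)\,d\xi.
\]
Integrating its modulus over $\G$, and using Lemma \ref{lem:good} and $\beta\leq y$, we get
\[
1-o(1)\leq\frac y{2\pi}\int_{-L-1}^{L+1}\kappa(e^\xi)\,d\xi.
\]
The lemma follows, since $L+1\leq(1-\e)\log N\leq y$.
\end{proof}

\subsection{Applying the smooth cutoff}
Take $x$ as in Lemma \ref{lem:kappa} and write $\kappa=\kappa(x)$. Let
\[
T_0:=y^4,\qquad T:=U/y^4,\qquad f:=K_{x,T_0}f_0.
\]
Since $\Var F_{T_0}\ll1/T_0$, Lemma \ref{lem:averages} gives
\begin{equation}\label{eq:normf}
\|f\|_1=\kappa+O(y^{-3})=(1+o(1))\kappa.
\end{equation}

We now compute $W_{x,T}f$. For all real $u$,
\[
2w(Tu)\check F_{T_0}(u)=\check F_{T_0}(u)-\sgn(u)\big(\check F_{T_0}(u)-\check F_T(u)\big)-T_0u(1-T|u|)_+.
\]
The function $u(1-|u|)_+$ is the Fourier transform of an integrable function. By scaling, the last term above therefore comes from a kernel of $L^1$ norm $O(T_0/T)$. Writing $\sinc v=(\sin v)/v$, a direct calculation shows that $\sgn(u)(\check F_{T_0}(u)-\check F_T(u))=\check\phi(u)$, where
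\[
\phi(t):=\frac{\sinc(t/T)-\sinc(t/T_0)}{\pi it}.
\]
We have $|\phi(t)|\ll1/T_0$ for $|t|\leq T_0$, and $|\phi(t)|\ll T/t^2$ for $|t|\geq T$. In between,
\[
|\phi(t)|=\frac1{\pi|t|}\Big(1+O\Big(\frac{T_0}{|t|}+\frac{t^2}{T^2}\Big)\Big).
\]
Also $(1-\sinc v)/v$ has finite total variation on $\R$. Consequently
\[
\|\phi\|_{L^1(\R)}=\frac2\pi\log\frac T{T_0}+O(1),\qquad\Var\phi\ll y^{-4},\qquad\int_{|t|>U/2}|\phi(t)|\,dt\ll y^{-4}.
\]
By Lemma \ref{lem:averages}, \eqref{eq:normf} and the bound $\kappa\geq y^{-2}$,
\[
\|W_{x,T}f\|_1=\half\|A_{\phi,x}f_0\|_1+O(\kappa)=\frac\kappa\pi\log\frac T{T_0}+O(\kappa).
\]

Finally we apply Lemma \ref{lem:smooth}. Its error term is $o(\kappa)$, because $T$ and $\|f\|_2\leq\|f_0\|_2$ are both at most $N^{o(1)}$. Dividing by \eqref{eq:normf}, we obtain
\[
\|S_N\|_1\geq\Big(\frac1\pi+o(1)\Big)\log\frac U{y^8}=\Big(\frac{(1-2\e)(1-3\e)}{2\pi}+o(1)\Big)\ell.
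\]
Since $\e$ is arbitrary, this proves Theorem \ref{thm:asymptotic}. \qed

\end{document}
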